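\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}

\begin{document}
\title{Expansive Diffeomorphisms of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hiraide and Lewowicz proved around 1990 that the two-sphere, like the circle, carries no expansive homeomorphism. We show that this fails in higher dimensions: infinitely many spheres carry smooth diffeomorphisms which are expansive together with all their $C^1$-small perturbations. The construction replaces a sink by an attractor built from an expanding map which is homotopic to a constant. We control its unstable directions by homotopy pseudo-orbits of frames, and we show that this homotopy information suffices to glue the attractor to a repeller without creating tangencies.
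\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Our subject is the question of which closed manifolds carry an expansive dynamical system. A homeomorphism $F$ of a compact metric space is {\it expansive} if there is $\delta>0$ so that any two distinct points $x$, $y$ satisfy $d(F^i(x),F^i(y))>\delta$ for some $i\in\ZZ$. The notion goes back to Utz~\cite{U}, and the spheres are the first manifolds on which to test it. The circle has no expansive homeomorphism~\cite{JU}, and by the theorem of Hiraide~\cite{Hi} and Lewowicz~\cite{L} neither does $S^2$. It has been an open problem whether a sphere of higher dimension can have one. We know of no earlier example on any simply connected closed manifold of positive dimension.

We answer this question by constructing diffeomorphisms with a stronger property. A diffeomorphism $F$ of a closed manifold is {\it quasi-Anosov} if $\sup_{i\in\ZZ}|DF^i(\xi)|=\infty$ for every nonzero tangent vector $\xi$.

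\begin{thm}
\label{thm:sphere}
If $n+1$ is a positive multiple of $2^{255}$, then the standard sphere $S^n$ admits a $C^\infty$ quasi-Anosov diffeomorphism.
\end{thm}

\begin{cor}
\label{cor:expansive}
For these $n$ there is a nonempty $C^1$-open set of expansive diffeomorphisms of $S^n$. In particular, $S^n$ admits a real analytic expansive diffeomorphism.
\end{cor}

We have made no attempt to lower the constant. The divisibility condition is there to provide many independent vector fields on $S^n$. Our method does not decide the remaining dimensions, and in particular it says nothing about $S^3$.

Earlier results point in the opposite direction. No sphere carries an Anosov diffeomorphism~\cite{Sh}, and Anosov diffeomorphisms are conjectured to exist only on infranilmanifolds (see~\cite{Spa} for a recent account). Vieitez~\cite{V} and Artigue, Brum and Potrie~\cite{ABP} proved that, under additional hypotheses, an expansive system in dimension three or in codimension one lives on a torus. Quasi-Anosov diffeomorphisms were studied by Ma\~n\'e~\cite{M1, M2}, who showed that they form the $C^1$-interior of the set of expansive diffeomorphisms. Franks and Robinson~\cite{FR} found the first one which is not Anosov, on the connected sum of two three-dimensional tori. In low dimensions the existence of such a map forces the fundamental group to be large~\cite{RUV}.

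Like Franks and Robinson we glue an attractor to a repeller so that stable and unstable directions are nowhere tangent. To obtain a sphere, both must lie in balls. The attractor also needs many unstable directions at every point, so that there is room for the unstable directions of the repeller. Most of the paper is devoted to a more precise form of the following statement.

\begin{thm}
\label{thm:cell}
Given $k$, for all large $n$ the map $x\mapsto x/2$ of $\RR^n$ can be deformed by a compactly supported isotopy to a diffeomorphism $f$ with the following properties. The derivative $Df$ has no bounded orbit off the zero section, and at every point the vectors with bounded forward orbit form a subspace of codimension at least $k$.
\end{thm}

The precise statements are in Section~\ref{sec:models}.

Our way of keeping track of unstable directions uses the language of the {\it homotopy shadowing} of Ishii and Smillie~\cite{IS}. Their idea is that the errors in a pseudo-orbit need not be small, provided that a path is chosen across each of them. In their setting a semi-conjugacy up to homotopy then produces a true semi-conjugacy, and a hyperbolic system can be studied through a non-invertible expanding model. We consider analogous paths for the derivative. The datum which we carry through our construction is a homotopy semi-conjugacy from a non-invertible model to the action of its derivative on unstable frames. It survives when the model is perturbed to a diffeomorphism, and on the wandering set its homotopy pseudo-orbits can be replaced continuously by true orbits. The gluing problem then reduces to homotopy theory by Gromov's convex integration~\cite{G}. We use the notions of~\cite{IS} rather than its theorems, since the action on frames is not hyperbolic.

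Several other ingredients are classical. The use of non-orientability to fit an attractor into a ball goes back to Plykin~\cite{P}. Lemma~\ref{lmm:robust} is a standard compactness argument (compare~\cite{M2, SS}). The thickening in Section~\ref{sec:diffeo} is the device which produces a H\'enon map from a polynomial.

The reader may find the following guide useful. In Section~\ref{sec:base} we construct one model. In Section~\ref{sec:spin} we raise its dimension and its number of unstable frames, while the number of stable directions along an axis stays bounded. In Section~\ref{sec:diffeo} we pass to diffeomorphisms. Sections~\ref{sec:tangency} and~\ref{sec:gluing} contain the gluing argument, and they can be read directly after Section~\ref{sec:models}.

\section{Quasi-hyperbolic maps and homotopy pseudo-orbits of frames}
\label{sec:qh}

\subsection{Quasi-hyperbolic maps}

Let $g$ be a smooth self-map of $\RR^m$ or of a closed ball in $\RR^m$. We do not assume that $g$ is invertible. An {\it orbit} is a sequence $(x_i)_{i\in\ZZ}$ with $g(x_i)=x_{i+1}$. A {\it tangent orbit} is an orbit $(x_i,\xi_i)_{i\in\ZZ}$ of $Dg$. We put
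$$E_x=E_x(g)\equiv\Bigl\{\xi\in\RR^m : \sup_{i\geq 0}|Dg^i_x(\xi)|<\infty\Bigr\}.$$
This is a linear subspace, and $E_x=(Dg_x)^{-1}(E_{g(x)})$.

\begin{dfn}
We say that $g$ is {\it quasi-hyperbolic} if every bounded tangent orbit $(x_i,\xi_i)$ has $\xi_i=0$ for all $i$.
\end{dfn}

\begin{lmm}
\label{lmm:robust}
Let $B$ be a closed ball and let $g : B\to{\rm int}\,B$ be quasi-hyperbolic. Then $g$ has a $C^1$-neighborhood $\mathcal V$ consisting of quasi-hyperbolic maps, so that $\{(f,x,\xi) : \xi\in E_x(f)\}$ is closed in $\mathcal V\times B\times\RR^m$.
\end{lmm}

\begin{proof}
There exist $N$ and $\mathcal V$ so that every segment $(x_i,\xi_i)_{|i|\leq N}$ of iterates of $Df$, with $f\in\mathcal V$, satisfies $|\xi_0|\leq\frac12\max|\xi_i|$. Otherwise we would have longer and longer segments, for maps tending to $g$, with $\max|\xi_i|=1$ and $|\xi_0|>\frac12$. A limit of these would be a nonzero bounded tangent orbit of $g$.

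A bounded tangent orbit of $f\in\mathcal V$ therefore satisfies $\sup|\xi_i|\leq\frac12\sup|\xi_i|$, so it vanishes. For $\xi\in E_x(f)$ the same inequality shows that $\sup_{i\geq0}|Df^i(\xi)|$ is attained for some $i<N$. Hence, after shrinking $\mathcal V$, there is a constant $C$ so that $\xi\in E_x(f)$ if and only if $|Df^i(\xi)|\leq C|\xi|$ for all $i\geq0$. This is a closed condition.
\end{proof}

\begin{dfn}
A smooth map $g : \RR^m\to\RR^m$ is a {\it cell map} if $g(x)=x/2$ outside a compact set. We write $\Lambda(g)$ for the set of points which lie on bounded orbits.
\end{dfn}

For a cell map every large ball $B$ about the origin satisfies $g(B)\subset{\rm int}\,B$, and $\Lambda(g)=\bigcap_{i\geq0}g^i(B)$. Thus $g^i(B)$ is contained in any given neighborhood of $\Lambda(g)$ when $i$ is large.

\subsection{Framings}
\label{sub:framing}

A {\it $k$-frame} is an injective linear map $U : \RR^k\to\RR^m$. It is {\it unstable at $x$} if its image meets $E_x$ only in $0$. Note that $U$ is unstable at $x$ if and only if $Dg_xU$ is an unstable frame at $g(x)$. Thus $Dg$ acts on the space of unstable frames.

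\begin{dfn}
\label{dfn:framing}
Let $X$ be a closed set with $g(X)\subset X$. A {\it $k$-framing} of $g$ over $X$ is a continuous field of $k$-frames $U(x)$, $x\in X$, together with a homotopy $U_t(x)$, $0\leq t\leq1$, so that $U_t(x)$ is unstable at $g(x)$ and
\begin{equation}
\label{eq:framing}
U_0(x)=Dg_xU(x),\qquad U_1(x)=U(g(x)).
\end{equation}
\end{dfn}

In the language of~\cite{IS}, a framing is a homotopy semi-conjugacy from $g : X\to X$ to the action of $Dg$ on unstable frames. It takes an orbit $(x_i)$ to the homotopy pseudo-orbit with points $U(x_i)$ and paths $U_t(x_i)$. We allow $k=0$, and we can always lower $k$ by discarding vectors.

By the Tietze theorem we may extend $U$, and then $U_t$, to continuous matrix valued functions on the whole domain of $g$ which still satisfy (\ref{eq:framing}). Suppose that $g$ is a quasi-hyperbolic cell map, or is as in Lemma~\ref{lmm:robust}. By that lemma the extended $U_t(x)$ is unstable for all $t$ and all $x$ in a neighborhood of $X$. For another map $f$ put
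\begin{equation}
\label{eq:perturb}
U^f_t(x)\equiv U_t(x)+(1-t)(Df_x-Dg_x)U(x)+t\bigl(U(f(x))-U(g(x))\bigr).
\end{equation}
Then $(U,U^f_t)$ satisfies (\ref{eq:framing}) for $f$. On a given compact subset of the above neighborhood, $U^f_t(x)$ is unstable for $f$ at $f(x)$ as soon as $f$ is sufficiently $C^1$-close to $g$, again by Lemma~\ref{lmm:robust}.

\subsection{A map of the plane}

We will use the following map whenever we fill in an expanding circle with a disk.

\begin{lmm}
\label{lmm:plane}
Let $d\geq2$ and let $\kappa$ be an increasing affine function with $\kappa(1)\geq10$. There are smooth maps $\lambda : \CC\to\CC$ and $a : \CC\to\RR^2$ with the following properties.
\begin{enumerate}
\item $\lambda(\rho e^{i\theta})=\kappa(\rho)e^{id\theta}$ for $\rho\geq1$, and $|\lambda(z)|\leq\kappa(1)$ for $|z|\leq1$.
\item $\Delta\equiv\{|\lambda|\leq2\}$ is a union of $d$ disjoint closed topological disks in $\{|z|<1\}$. Near $\Delta$ the map $\lambda$ is holomorphic, and $|\lambda'|\geq2$ on $\Delta$.
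\item $|a|\leq1$, and the support of $a$ lies in $\{|z|<1\}\setminus\Delta$.
\item $D\lambda$ is invertible except at $0$, and $Da$ is invertible at $0$.
\end{enumerate}
\end{lmm}

\begin{proof}
Redefine $\kappa$ on $[0,1)$ so that it is smooth, $\kappa'(\rho)>0$ for $\rho>0$, and $\kappa(\rho)=C\rho^d$ as long as this is at most $6$, where $C$ is large. Let $\phi$ be a diffeomorphism supported in $\{|z|<10\}$ with $\phi(z)=z+3$ for $|z|\leq6$. Put $\lambda(\rho e^{i\theta})\equiv\phi(\kappa(\rho)e^{id\theta})$. Then $\Delta=\{|Cz^d+3|\leq2\}$, and on this set $|\lambda'(z)|=d|Cz^d|/|z|\geq2$. Let $a$ be the identity cut off to a small neighborhood of $0$.
\end{proof}

\section{Models and cell diffeomorphisms: Definitions and results}
\label{sec:models}

In this section we define the non-invertible models and state our results about them. The proofs occupy Sections~\ref{sec:base}, \ref{sec:spin} and~\ref{sec:diffeo}. Throughout the paper we fix the constants
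$$s\equiv129,\qquad c\equiv125,\qquad q\equiv s+c=254.$$
What matters is only that they do not depend on the dimension.

The first definition describes maps which can be made invertible by adding $s$ variables.

\begin{dfn}
A {\it slide} of $\RR^m$ is a map $x\mapsto\Phi_{A(x)}(x)$, where $(\Phi_w)_{w\in\RR^s}$ is a smooth family of diffeomorphisms of $\RR^m$ supported in a common compact set, and $A : \RR^m\to\RR^s$ is smooth with compact support.
\end{dfn}

A compactly supported diffeomorphism is a slide. So is any smooth map which is the identity outside a compact set and changes at most $s$ of the coordinates. In that case we take $A(x)$ to be the displacement of $x$, and $\Phi_w$ to be the time-one map of the constant vector field $w$ cut off outside a large ball.

\begin{dfn}
\label{dfn:model}
A {\it model of dimension $m$ and rank $k$} is a quasi-hyperbolic cell map $g$ of $\RR^m$ for which there exist $r_0>0$ and a linear subspace $S$ of codimension $c$ containing $e_1$ with the following properties. Put
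$$L\equiv\{re_1 : |r|\geq r_0\},\qquad X(g)\equiv\Lambda(g)\cup\bigcup_{i\geq0}g^i(L).$$
\begin{enumerate}
\item $g(x)=\sigma_l\circ\cdots\circ\sigma_1(x/2)$, where the $\sigma_j$ are slides whose data $\Phi$ and $A$ are supported in $\{|x|<r_0/2\}$.
\item $E_x\cap S=0$ for $x\in L$.
\item There is a $k$-framing over $X(g)$ so that on the positive and negative halves of $L$ we have $U=U^{\pm}$ and $U_t=\frac{1+t}{2}U^{\pm}$, where $U^{\pm}$ are constant frames in $S\cap e_1^{\perp}$.
\end{enumerate}
\end{dfn}

By (i) we have $g(x)=x/2$ for $|x|\geq r_0$, and $|g(x)|\leq r_0/2$ for $|x|\leq r_0$. The set $X(g)$ is closed and forward invariant, and outside the ball of radius $r_0$ it coincides with $L$. We are free to increase $r_0$.

Put $m_0\equiv129$ and $m_k\equiv m_{k-1}+3k+256$.

\begin{thm}
\label{thm:models}
For every $k\geq0$ and every $m\geq m_k$ there is a model of dimension $m$ and rank $k$.
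\end{thm}

Next we describe the invertible systems which models produce.

\begin{dfn}
A {\it cell diffeomorphism} is a diffeomorphism of $\RR^n$ which is joined to $x\mapsto x/2$ by a smooth isotopy equal to $x/2$ outside a fixed compact set.
\end{dfn}

Let $f$ be a cell diffeomorphism. The map $x\mapsto 2^{-j}f^{-j}(x)$, with $j$ large, conjugates $f$ on $\RR^n\setminus\Lambda(f)$ to $x\mapsto x/2$ on $\RR^n\setminus\{0\}$, and it is the identity near infinity. Using the coordinates $\omega=x/|x|$ and $t=\log_2|x|$ on the target, we identify $\RR^n\setminus\Lambda(f)$ with $S^{n-1}\times\RR$. Then $f$ becomes $t\mapsto t-1$, and the space of these orbits is
$$O\equiv S^{n-1}\times\RR/\ZZ.$$
If $f$ is quasi-hyperbolic, the spaces $E_x$ descend to a closed subset $E\subset TO$. The vector fields $|x|e_1,\ldots,|x|e_n$ on $\RR^n\setminus\{0\}$ also descend to $O$. We call a field of $k$-frames on $O$ {\it standard} if it is homotopic, through fields of frames, to $(|x|e_1,\ldots,|x|e_k)$.

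\begin{thm}
\label{thm:diffeo}
Suppose that there is a model of dimension $m$ and rank $k$, and put $n=m+s$. Then there is a quasi-hyperbolic cell diffeomorphism $f$ of $\RR^n$ with a $k$-framing over $\Lambda(f)$. Moreover, there exist
\begin{enumerate}
\item a standard field of $k$-frames $V$ on $O$ whose span meets $E$ only in zero, and
\item an embedded circle $C\subset O$ generating $\pi_1(O)$ and an orientable subbundle $S\subset TO|_C$ of corank $q$ which contains $V|_C$ and meets $E$ only in zero.
\end{enumerate}
\end{thm}

Both theorems are proved in Section~\ref{sec:diffeo}.

\section{An expanding system which is homotopic to a constant}
\label{sec:base}

The goal of this section is the following statement.

\begin{prp}
\label{prp:base}
There is a model of dimension $129$ and rank $0$.
\end{prp}

We start from an expanding map of a flat manifold and attach families of disks which kill its homology in the limit. The disks have lower dimension than the manifold, so they could not kill a fundamental class. This is why Klein bottles appear.

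\subsection{The space and the map}

Write $\TT=\RR/\ZZ$. Let $Y$ be the quotient of $\RR^3\times\TT^3\times\TT^4$, with coordinates $(\theta,\varphi,\psi)$, by the group generated by the three maps $(\theta_j,\varphi_j)\mapsto(\theta_j+1,-\varphi_j)$. It is the product of three Klein bottles and $\TT^4$, and we embed it in $\RR^{20}$. It has the expanding map
$$g_Y(\theta,\varphi,\psi)\equiv(3\theta,10\varphi,10\psi).$$

For $1\leq j\leq7$ we define a torus $T_j$, an integer $d_j$ and an immersion $p_j : \TT\times T_j\times\RR^3\to Y$. For $j\leq3$ put $T_j\equiv\TT^{j-1}$, $d_j\equiv3$ and
$$p_j(t,\tau,\eta)\equiv\bigl(\theta=(\tau,t,0),\ \varphi=0,\ \psi=(\eta,0)\bigr).$$
For $j\geq4$ put $T_j\equiv(\RR/2\ZZ)^3\times\TT^{j-4}$, $d_j\equiv10$ and, writing $\tau=(\tau',\tau'')$,
$$p_j(t,\tau,\eta)\equiv\bigl(\theta=\tau',\ \varphi=(\tfrac13,\tfrac13,\tfrac13)+\eta,\ \psi=(\tau'',t,0)\bigr).$$
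Here $0$ stands for as many zeros as are needed. In both cases
\begin{equation}
\label{eq:equivariant}
g_Y(p_j(t,\tau,\eta))=p_j(d_jt,g_j(\tau),10\eta),
\end{equation}
where $g_j$ is the linear expanding map of $T_j$ which multiplies $\theta$-coordinates by $3$ and $\psi$-coordinates by $10$.

Write $\RR^{125}=\RR^{20}\times(\RR^{15})^7$ and embed each $T_j$ in $\RR^{12}$. For $z\ne0$ let $t(z)\equiv\arg z/2\pi$. We define a smooth map $\iota_j : \CC\times T_j\to\RR^{125}$ as follows. Its component in $\RR^{20}$ is $p_j(t(z),\tau,(|z|,0,0))$ for $|z|\geq1$, and it is arbitrary for $|z|<1$. Its component in the $j$-th copy of $\RR^{15}$ is $b(z)(1,z,\tau)$, where $b$ is a smooth function which is positive for $|z|<2$ and zero elsewhere. Its other components vanish.

Then $\iota_j$ is an immersion. It maps $\{|z|\geq2\}\times T_j$ into $Y$, and it embeds $\{|z|<2\}\times T_j$ as a submanifold $Z_j$. The sets $Y,Z_1,\ldots,Z_7$ are disjoint. Their union $X$ is compact, and it is obtained from $Y$ by attaching each $D^2\times T_j$ along a map homotopic to $p_j(\cdot,\cdot,0)$.

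Take $\lambda$ and $a$ from Lemma~\ref{lmm:plane} with $d=d_j$ and $\kappa(\rho)=10\rho$. Define $\mu_j : \CC\times T_j\to X$ by
$$\mu_j(z,\tau)\equiv
\begin{cases}
\iota_j(\lambda(z),g_j(\tau)) & \text{if } z\notin{\rm supp}\,a,\\
p_j\bigl(t(\lambda(z)),g_j(\tau),(|\lambda(z)|,a(z))\bigr) & \text{if } |\lambda(z)|>2.
\end{cases}$$
The two open sets cover $\CC$, and the formulas agree on their intersection. By Lemma~\ref{lmm:plane} (iv) the map $\mu_j$ is an immersion. Define $g_X : X\to X$ to be $g_Y$ on $Y$ and $\mu_j\circ\iota_j^{-1}$ on $Z_j$.

\begin{lmm}
\label{lmm:Xexpands}
The map $g_X$ extends to a smooth map from a neighborhood of $X$ into $X$ which has no nonzero bounded tangent orbit.
\end{lmm}

\begin{proof}
Let $\pi$ be the projection to $\RR^{20}$ followed by the nearest point projection to $Y$, where this is defined. Let $\pi_j$ be a tubular projection onto $Z_j$ followed by $\iota_j^{-1}$. By (\ref{eq:equivariant}) we have $\mu_j=g_Y\circ\pi\circ\iota_j$ for $|z|\geq1$. We extend $g_X$ as $g_Y\circ\pi$ near $Y$ and near the part $|z|\geq3/2$ of $Z_j$, and as $\mu_j\circ\pi_j$ near the part $|z|\leq4/3$ of $Z_j$. Near the remaining part both maps take values in $Y$, and they agree on $X$. There we interpolate between them with a cutoff function and project the result to $Y$.

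Let $(x_i,\xi_i)$ be a bounded tangent orbit. All $x_i$ lie in $X$. If they all lie in $Y$, then all $\xi_i$ are tangent to $Y$, and they vanish because $g_Y$ is expanding.

Otherwise, since $g_X(Y)\subset Y$ and $g_X(Z_j)\subset Z_j\cup Y$, there is $j$ so that $x_i=\iota_j(z_i,\tau_i)$ with $z_i\in\Delta$ for all sufficiently negative $i$. Near these points $g_X=\iota_j\circ(\lambda\times g_j)\circ\pi_j$, so $\xi_i$ is tangent to $Z_j$ for all sufficiently negative $i$. Since $\mu_j$ is an immersion, a nonzero vector tangent to $Z_j$ is mapped to a nonzero vector. The image is tangent to $Z_j$ if its base point is in $Z_j$, and tangent to $Y$ if its base point is in $Y$. Thus such a vector is either expanded forever by $\lambda\times g_j$ over $\Delta\times T_j$, or eventually expanded by $g_Y$. Hence $\xi_i=0$ for all sufficiently negative $i$, and so for all $i$.
\end{proof}

\subsection{The homotopy class}

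\begin{lmm}
\label{lmm:null}
Some iterate of $g_X : X\to X$ is homotopic to a constant.
\end{lmm}

\begin{proof}
The space $X$ has the homotopy type of a finite complex. So it is enough to show that the mapping telescope of $g_X$ is contractible. By the theorems of Hurewicz and Whitehead, this follows if the direct limits under $g_X$ of $\pi_1(X)$ and of the reduced homology of $X$ over every field are trivial.

Since we attach only cells of dimension at least two, $\pi_1(X)$ is generated by the classes of the coordinate circles of $Y$. The disks kill the $\theta$-circles and the $\psi$-circles. The relation in the group of the Klein bottle then shows that each $\varphi$-circle has order at most two. As $g_Y$ raises it to the tenth power, $g_X$ acts trivially on $\pi_1(X)$.

For homology we use the exact sequence of the pair $(X,Y)$. We have
$$H_*(X,Y)=\bigoplus_{j=1}^7H_{*-2}(T_j).$$
The map $g_X$ acts on the $j$-th summand as $d_j(g_j)_*$. The boundary map $\partial$ sends a class $x$ in this summand to $(p_j)_*([\TT]\times x)$. We also note that
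\begin{equation}
\label{eq:torus}
\widetilde H_*(\TT^l)=\bigoplus_{j=1}^l\,[\TT_j]\times H_*(\TT^{j-1}),
\end{equation}
where $\TT_j$ is the $j$-th circle and $\TT^{j-1}$ is the product of the preceding ones.

Suppose first that the characteristic is not $2$. Then the projection of a Klein bottle to its $\theta$-circle is an isomorphism in homology, and hence so is $(\theta,\psi) : Y\to\TT^7$. This projection turns $p_j(\cdot,\cdot,0)$ into the product of the identity of $\TT_j$ with a covering of tori $T_j\to\TT^{j-1}$ of degree $1$ or $8$. Such a covering is an isomorphism in homology. By (\ref{eq:torus}) the map $\partial : H_*(X,Y)\to\widetilde H_{*-1}(Y)$ is an isomorphism, so $\widetilde H_*(X)=0$.

Now suppose that the characteristic is $2$. Then $g_X$ acts as the identity on the summands with $j\leq3$ and as zero on the others. On a Klein bottle $g_Y$ fixes the class of the $\theta$-circle, kills that of the $\varphi$-circle, and kills the top class because the degree is $30$. It also kills the reduced homology of $\TT^4$. By the K\"unneth formula, $g_Y$ acts on $\widetilde H_*(Y)$ as a projection onto the reduced homology of the torus $\{\varphi=0,\psi=0\}\cong\TT^3$. By (\ref{eq:torus}) the map $\partial$ induces an isomorphism of the direct limits. Direct limits are exact, so the limit of $\widetilde H_*(X)$ is zero.
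\end{proof}

\subsection{The first model}

\begin{proof}[Proof of Proposition~\ref{prp:base}]
By Lemma~\ref{lmm:null} some iterate of $g_X$ is null-homotopic as a map from a compact smooth neighborhood of $X$ into $X$. It therefore extends to a continuous map $\RR^{125}\to X$. We approximate this by a smooth map into the domain of $g_X$, without changing it near $X$, and compose with $g_X$. The result is a smooth map $G : \RR^{125}\to X$ which is equal to an iterate $g_X^N$ near $X$. By Lemma~\ref{lmm:Xexpands} it is quasi-hyperbolic.

It remains to arrange the behavior at infinity. Place the origin of $\RR^{125}$ at the fixed point $(0,0,0)\in Y$. Extend the four vector fields $\partial/\partial\psi_j$ on $Y$ to compactly supported fields on $\RR^{125}$. Composing their flows we get diffeomorphisms $\Theta_w$, $w\in\RR^4$, so that $\Theta_0$ is the identity and $\Theta_w|_Y$ is the translation $\psi\mapsto\psi+w$. All the sets $\Theta_w(X)$ lie in one ball $\{|x|\leq C\}$.

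Let $\nu$ be a smooth, odd, nondecreasing function with $\nu'(0)>0$ and $\nu=1$ on $[1,\infty)$. For $y\in\RR^4$ put
$$w(y)\equiv\bigl(\nu(y_1),\,\nu'(y_1)y_2,\,\nu'(y_1)y_3,\,\nu'(y_1)y_4\bigr).$$
Let $\chi : \RR^4\times\RR^{125}\to[0,1]$ be smooth, compactly supported and equal to $1$ near $\{|y|\leq1,|x|\leq C\}$. Define
$$g(y,x)\equiv\bigl(y/2,\ \chi\,\Theta_{w(y)}(G(x))+(1-\chi)\,x/2\bigr),\qquad\chi=\chi(y,x).$$
This is a cell map of $\RR^{129}$, and it satisfies Definition~\ref{dfn:model} (i) because $s=129$. On a bounded tangent orbit the $y$-components of the points and of the vectors vanish, and $|x|\leq C$. So such an orbit is a tangent orbit of $G$, and $g$ is quasi-hyperbolic.

Put $S\equiv\RR^4\times0$. Consider a point $(re_1,0)$ with $|r|>1$ and a vector $(\zeta,0)\in S$ there. For $|y_1|>1$ we have $w(y)\in\ZZ^4$, so $g(y,0)=(y/2,0)$. For $|y|\leq1$ and $x\in Y$ we have $g(y,x)=(y/2,\Theta_{w(y)}(g_Y^N(x)))$. On the $y_1$-axis $Dw=\nu'(y_1)I$. Hence the $i$-th image of our vector is $(2^{-i}\zeta,c_i\zeta)$, with the second component in the $\psi$-directions, where
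$$c_0=0,\qquad c_{i+1}=10^Nc_i+2^{-i}\nu'(2^{-i}r).$$
Since $\nu'\geq0$ and $\nu'(0)>0$, we get $c_i\to\infty$. This proves Definition~\ref{dfn:model} (ii), and (iii) is empty for $k=0$.
\end{proof}

\section{Spinning a model}
\label{sec:spin}

In this section we rotate a model about a distant axis and triple the angle of rotation. This adds one dimension, and the new direction is unstable. A new invariant set necessarily appears near the axis. We supply it with unstable frames by taking its product with an auxiliary diffeomorphism.

\begin{prp}
\label{prp:spin}
Let $g$ be a model of dimension $m$ and rank $k$. Let $h$ be a quasi-hyperbolic cell diffeomorphism of $\RR^p$, $p\geq0$, with a $k$-framing $(U^h,U^h_t)$ over $\Lambda(h)$. If $m-c\geq p+2k+4$, then there is a model of dimension $m+1$ and rank $k+1$.
\end{prp}

\begin{proof}
We write points of $\RR^m$ as $(r,w)$ with $w\in e_1^\perp$, and we put $S_0\equiv S\cap e_1^\perp$. Since $\dim S_0\geq p+2k+3$, we can choose orthonormal coordinates $w=(y,v,u)$, with $y\in\RR^p$ and $v\in\RR^2$, so that the $y$-space and the $v$-space lie in $S_0$. We can also choose a $(k+1)$-frame $U^{\rm mid}$ in the intersection of $S_0$ with the $u$-space, whose image is orthogonal to that of $U^+$.

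\vspace{0.3cm}

\noindent
{\bf Step I:} {\it The Map.}

\vspace{0.1cm}

Put $R\equiv8r_0+19$. The new space is $\CC\times e_1^\perp$ with coordinates $(z,w)$. For $z\ne0$ we also use the coordinates $(\theta,r,w)$, where $z=(R-r)e^{i\theta}$. Take $\lambda$, $a$ and $\Delta$ from Lemma~\ref{lmm:plane} with $d=3$ and $\kappa(\rho)=(R+\rho)/2$. For $|z|\geq1$ the map $\lambda$ is $(\theta,r)\mapsto(3\theta,r/2)$.

Let $\varepsilon>0$ be small. Let $h_t$ be an isotopy from $h_0(y)=y/2$ to $h_1=h$. After conjugating by a homothety we may assume that $h_t(y)=y/2$ for $|y|\geq\varepsilon$. Choose a smooth function $b(z,v,u)\in[0,1]$ with compact support in $\{|z|<1\}$, so that for $|(v,u)|\leq1$ it depends only on $z$ and is equal to $1$ near $\Delta$. Put
$$H(z,y,v,u)\equiv(z/2,\ h_{b(z,v,u)}(y),\ v/2,\ u/2).$$
Let $\chi\in[0,1]$ be a smooth, compactly supported function of $|(z,w)|$, equal to $1$ on the ball $B'$ of radius $5R$, with $|\chi'|<2/R$. Put
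$$\sigma(z,y,v,u)\equiv(z,y,v,u)+\chi\cdot(\lambda(2z)-z,\ 0,\ \varepsilon a(2z),\ 0).$$
Finally let $\hat\sigma_j$ be the slide which preserves $\theta$ and acts on $(r,w)$ as the slide $\sigma_j$ of $g$. It is the identity unless $|(r,w)|<r_0/2$. We define
$$g'\equiv\hat\sigma_l\circ\cdots\circ\hat\sigma_1\circ\sigma\circ H.$$
The map $x\mapsto H(2x)$ is a compactly supported diffeomorphism, and $\sigma$ changes only four coordinates. Thus $g'$ is a cell map satisfying Definition~\ref{dfn:model} (i).

We have $|g'(x)|\leq|x|/2+2R$, so $B'$ is forward invariant and contains all bounded orbits. On $B'$ the map is given by
\begin{align}
g'(\theta,r,w)&=(3\theta,\ g(r,w)) && \text{if } |z|\geq1, \label{eq:outer}\\
g'(z,y,v,u)&=(\lambda(z),\ h_b(y),\ v/2+\varepsilon a(z),\ u/2) && \text{if } |z|\leq1. \label{eq:inner}
\end{align}
A point of $B'$ with $|z|\geq1$ is mapped to a point with $|z|\geq(R+1)/2$. Write $E'$ for $E(g')$. It follows from (\ref{eq:outer}) that
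\begin{equation}
\label{eq:E}
E'_{(\theta,r,w)}=0\oplus E_{(r,w)}(g)\qquad\text{on } B'\cap\{|z|\geq1\}.
\end{equation}

Put $S'\equiv\CC\oplus S_0$, which has codimension $c$, and
$$L'\equiv\{(z,0) : z\in\RR,\ |z|\geq R+r_0\}.$$
At the points of $L'\cap B'$ the pair $(r,w)$ is on the negative half of $L$, so $E'\cap S'=0$ there by (\ref{eq:E}). A point of $L'\setminus B'$ is mapped into $L'$. At such a point $Dg'$ is a positive diagonal matrix, equal to $1/2$ on the $w$-space, so it preserves $S'$. Hence $E'\cap S'=0$ on all of $L'$. This gives Definition~\ref{dfn:model} (ii), with the real $z$-axis as the first axis.

\vspace{0.3cm}

\noindent
{\bf Step II:} {\it Quasi-hyperbolicity.}

\vspace{0.1cm}

Let $\Gamma\subset\Delta$ be the compact set of points whose forward $\lambda$-orbit stays in $\{|z|<1\}$. Put
\begin{align*}
Z&\equiv\{|z|\leq1,\ y\in\Lambda(h),\ v=0,\ u=0\},\\
W&\equiv\{1\leq|z|\leq(R+3)/2,\ |w|\leq2\varepsilon\}.
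\end{align*}
By (\ref{eq:inner}) we have $g'(Z)\subset Z\cup W$, and $Z\cap\{|z|=1\}\subset W$. On $W$ we have $r\geq4r_0$, and $(r,w)$ is close to a compact segment of the positive half of $L$. By (\ref{eq:E}) and Lemma~\ref{lmm:robust} we can choose $\varepsilon$ so small that
\begin{equation}
\label{eq:W}
E'\cap S'=0\qquad\text{on } W.
\end{equation}

\vspace{0.2cm}

\noindent
{\bf Claim.} {\it Let $x=(z,y,0,0)\in Z$ and let $\xi=(\xi_z,\xi_y,0,\xi_u)\in S'\cap E'_x$. If $z\in\Gamma$, then $\xi_z=0$ and $\xi_y\in E_y(h)$. If $z\notin\Gamma$, then $\xi=0$.}

\vspace{0.2cm}

Indeed, near the points of $Z$ with $z\in\Delta$ the map $g'$ is the product of $\lambda$, $h$ and $1/2$. This gives the first assertion. If $z\notin\Gamma$, consider the first iterate of $x$ with $|z|\geq1$. It lies in $W$, and by (\ref{eq:inner}) the corresponding image of $\xi$ lies in $S'$. By (\ref{eq:W}) this image is zero. All the steps but the last are given by the product map, whose derivative is injective and keeps $\xi_v=0$. The last step is also injective on vectors with $\xi_v=0$: the $z$- and $v$-components of the image determine $\xi_z$ by Lemma~\ref{lmm:plane} (iv), the $u$-component determines $\xi_u$, and then the $y$-component determines $\xi_y$. This proves the claim.

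Now let $(x_i,\xi_i)$ be a bounded tangent orbit. If $|z_i|\geq1$ for all $i$, it vanishes by (\ref{eq:outer}) and the quasi-hyperbolicity of $g$. Otherwise $z_i\in\Delta$ for all sufficiently negative $i$. For these $i$ the $v$- and $u$-components of $x_i$ and $\xi_i$ are halved at each step, so by boundedness they vanish. Then $y_i\in\Lambda(h)$, so $x_i\in Z$. If $z_i\notin\Gamma$, the claim gives $\xi_i=0$. If $z_i\in\Gamma$, we have a bounded tangent orbit of $\lambda\times h$ over $\Gamma\times\Lambda(h)$, and it vanishes because $\lambda$ is expanding and $h$ is quasi-hyperbolic. Thus $g'$ is quasi-hyperbolic.

\vspace{0.3cm}

\noindent
{\bf Step III:} {\it The Framing.}

\vspace{0.1cm}

Extend the framing of $g$ to $\RR^m$ as in Subsection~\ref{sub:framing}. By Definition~\ref{dfn:model} (iii) we can do this so that $U=U^+$ for $r\geq2r_0$ and $U_t=\frac{1+t}2U^+$ for $r\geq4r_0$. The frames $U_t$ are unstable on an open neighborhood of $X(g)$ which does not depend on $\varepsilon$.

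Let $X_1\subset\RR^m$ be the union of $X(g)\cap\{|r|\leq R-1\}$ and the forward $g$-orbit of the set of pairs $(r,w)$ occurring in $W$. It is compact and forward invariant. For small $\varepsilon$ it lies in the above neighborhood, since late iterates are close to $\Lambda(g)$ and the finitely many early ones are close to iterates of $L$. Put
$$X'\equiv Z\cup L'\cup\{(\theta,r,w) : (r,w)\in X_1\}.$$
This set is closed and forward invariant under $g'$, and by Step II it contains $\Lambda(g')$.

For $x\in X'$ we write $x'=g'(x)$, and we write $z$, $z'$ for the $z$-coordinates of $x$, $x'$. We use three fields of $(k+1)$-frames on $X'$, each with a homotopy. The first is
$$U^{\rm in}(x)\equiv(1,\,U^h(y)),\qquad U^{\rm in}_t(x)\equiv(\lambda'(z)^{1-t},\,U^h_t(y)),$$
where the first vector is in the $z$-plane. The frame is defined on $Z$, and the homotopy on $Z\cap\{z\in\Delta\}$ by means of a branch of $\log\lambda'$ on each disk of $\Delta$. The second is $U^{\rm mid}$, with $U^{\rm mid}_t\equiv\frac{1+t}2U^{\rm mid}$. The third is
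$$U^{\rm out}(x)\equiv\Bigl(\frac{iz}{|z|},\,U(r,w)\Bigr),\qquad
U^{\rm out}_t(x)\equiv\Bigl(\bigl((1-t)\delta(x)+t\bigr)\frac{iz'}{|z'|},\,U_t(r,w)\Bigr),$$
where $r=R-|z|$. Here $\delta$ is a positive continuous function on $X'$ so that $Dg'(iz/|z|)=\delta(x)\,iz'/|z'|$ for $|z|\geq1$. The frame is defined for $|z|\geq1$, and the homotopy for $|z'|\geq1$.

Choose continuous functions $\alpha,\beta : \CC\to[0,1]$ as follows. We require $\alpha=1$ on $\Gamma$, with the support of $\alpha$ in $\{|z|<1,\ |\lambda(z)|<1\}$. We require $\beta=0$ for $|z|\leq2$ and $\beta=1$ for $|z|\geq3$. Put $\gamma\equiv1-\alpha-\beta$ and $\alpha_t\equiv(1-t)\alpha(z)+t\alpha(z')$, and define $\beta_t$ and $\gamma_t$ in the same way. We set
$$U'\equiv\alpha U^{\rm in}+\gamma U^{\rm mid}+\beta U^{\rm out},\qquad
U'_t\equiv\alpha_tU^{\rm in}_t+\gamma_tU^{\rm mid}_t+\beta_tU^{\rm out}_t.$$
If $\alpha_t>0$ then $|z'|<1$, and hence $x\in Z$ and $z\in\Delta$. If $\beta_t>0$ then $|z'|>2$. So each term is defined where it is needed, and $\alpha_t\beta_t=0$. The relations (\ref{eq:framing}) hold term by term, by (\ref{eq:outer}), (\ref{eq:inner}) and the form of $Dg'$ along $L'$. We check that $U'_t(x)$ is unstable at $x'$.

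If $\alpha_t=1$, this follows from the claim applied at $x'$.

If $\beta_t=1$, it follows from (\ref{eq:E}) when $x\in B'$ and $|z|\geq1$. In the remaining cases $x'$ lies in $W$ or in $L'$, and $U^{\rm out}_t(x)$ is a frame in $S'$, so it is unstable.

If $\gamma_t>0$, then $z\notin\Gamma$ and $|z|<3$. Hence either $x'\in W$, or $x'\in Z$ with $z'\notin\Gamma$. All the terms which occur take values in $S'$, and the other terms are orthogonal to the image of $U^{\rm mid}$. Thus $U'_t(x)$ is a frame in $S'$. In the first case it is unstable by (\ref{eq:W}). In the second case $\beta_t=0$, so its $v$-component vanishes, and it is unstable by the claim.

Therefore $(U',U'_t)$ is a $(k+1)$-framing over $X'$. Far out on $L'$ we have $U'=(\pm i,U^-)$ and $\delta=1/2$, so $U'_t=\frac{1+t}2U'$. This gives Definition~\ref{dfn:model} (iii) when the new $r_0$ is large.
\end{proof}

\section{Cell diffeomorphisms associated to models}
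\label{sec:diffeo}

In this section we prove Theorems~\ref{thm:diffeo} and~\ref{thm:models}. In the first two subsections $g$ is a model of dimension $m$ and rank $k$, and $n=m+s$.

\subsection{Thickening}

To a slide $\sigma(x)=\Phi_{A(x)}(x)$ and $\varepsilon>0$ we associate the map
$$\sigma^\varepsilon(x,w)\equiv\bigl(\Phi_{A(x)+\varepsilon w}(x),\ \varepsilon(A(x)+\varepsilon w)\bigr)$$
of $\RR^m\times\RR^s$. It is the composition of $(x,w)\mapsto(x,A(x)+\varepsilon w)$ and $(x,w)\mapsto(\Phi_w(x),\varepsilon w)$, so it is an orientation preserving diffeomorphism. Put
$$f_\varepsilon(x,w)\equiv\sigma_l^\varepsilon\circ\cdots\circ\sigma_1^\varepsilon(x/2,w/2).$$
Let $B\subset\RR^n$ be the ball of radius $8r_0$. As $\varepsilon\to0$ the map $f_\varepsilon$ converges in $C^1$ on $B$ to $f_0(x,w)\equiv(g(x),0)$. The limit is quasi-hyperbolic, it maps $B$ into its interior, and $E(f_0)=E(g)\oplus\RR^s$. We regard $\RR^m$ as a subspace of $\RR^n$, so that the framing of $g$ is a framing of $f_0$. For $|x|\geq r_0$ we have $f_\varepsilon(x,w)=(x/2,\varepsilon^{2l}w/2)$.

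Put $I\equiv\{re_1 : 2r_0\leq r\leq4r_0\}$. Extend the framing to $B$, and choose a compact neighborhood of $X(g)\cap B$ in $B$ on which it is unstable. Let $\mathcal N$ be the interior of this neighborhood. Then $\mathcal N$ contains the forward $f_0$-orbit of $I$, and it contains $f_0^N(B)$ for some $N$. By Lemma~\ref{lmm:robust} and (\ref{eq:perturb}) we can fix $\varepsilon$ so small that the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $f_\varepsilon : B\to{\rm int}\,B$ is quasi-hyperbolic, and $E(f_\varepsilon)\cap S=0$ on $I$. The ball of radius $2r_0$ is also mapped into its interior.
\item $\mathcal N$ contains $f_\varepsilon^N(B)$ and the forward $f_\varepsilon$-orbit of $I$.
\item There is a pair $(U,U_t)$ satisfying (\ref{eq:framing}) for $f_\varepsilon$, so that $U_t(x)$ is unstable for $x\in\mathcal N$ and takes values in $S$ for $x\in I$.
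\end{enumerate}

\begin{lmm}
\label{lmm:extend}
There is a cell diffeomorphism $f$ of $\RR^n$ which agrees with $f_\varepsilon$ on $B$ and has all of its bounded orbits in $B$.
\end{lmm}

\begin{proof}
Any two orientation preserving embeddings of a closed ball in $\RR^n$ differ by a compactly supported ambient isotopy~\cite[Chapter 8]{H}. So $f_\varepsilon|_B$ extends to a cell diffeomorphism $f_1$. Choose a ball $B^+$ slightly larger than $B$ with $f_1(B^+)\subset B$, and a ball $B_1\supset B^+$ outside of which $f_1(x)=x/2$. Let $\phi$ be a compactly supported radial diffeomorphism, equal to the identity on $B$, with $|\phi(x)|\leq|x|$ and $\phi(B_1)\subset B^+$. Put $f\equiv f_1\circ\phi$. Then $f(B_1)\subset B$, and $|f(x)|\leq|x|/2$ outside $B_1$.
\end{proof}

By (a), (b) and (c) this $f$ is quasi-hyperbolic and has a $k$-framing over $\Lambda(f)\subset\mathcal N$.

\subsection{Shadowing of frames}

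We now replace the homotopy pseudo-orbits of frames over $\RR^n\setminus\Lambda(f)$ by true orbits of $Df$ which depend continuously on the base point.

\begin{proof}[Proof of Theorem~\ref{thm:diffeo}]
Call a continuous function $\tau$ on $\RR^n\setminus\Lambda(f)$ a {\it time function} if $\tau\circ f=\tau+1$ and $\{\tau\geq0\}\subset\mathcal N$. Time functions form a convex set. Given one, we define a field of frames $V$ on $\{1\leq\tau\leq2\}$ by
\begin{equation}
\label{eq:V}
V(f(x))\equiv U_{1-\tau(x)}(x)\qquad(0\leq\tau(x)\leq1).
\end{equation}
By (\ref{eq:framing}), if $\tau(x)=1$ then $V(x)=U(x)$ and $V(f(x))=Df_xV(x)$. Hence $V$ extends to a continuous $Df$-invariant field of unstable frames on $\RR^n\setminus\Lambda(f)$, and it descends to $O$. By convexity its homotopy class does not depend on $\tau$.

We show that $V$ is standard. Let $B_2$ be the ball of radius $2^T$, with $T$ so large that the isotopy from $f$ to $x/2$ is constant for $|x|\geq2^{T-2}$. Choose $j$ with $f^j(B_2)\subset\mathcal N$, and pull back $(U,U_t)$ by $f^j$. We obtain a pair on $B_2$ satisfying (\ref{eq:framing}). Applying (\ref{eq:V}) to this pair and to the function $T-t$, where $t$ is the coordinate on $S^{n-1}\times\RR$, gives the field associated with the time function $T-t-j$.

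Now consider all pairs of a field of frames and a homotopy of frames on $B_2$ which satisfy (\ref{eq:framing}), without requiring the frames to be unstable. The ball is contractible, and the space of $k$-frames in $\RR^n$ is simply connected because $n-k\geq2$. So any two such pairs are homotopic, and they give homotopic fields on $O$. The isotopy provides a path $P_t(x)$ of invertible matrices from $Df_x$ to the identity, which consists of positive scalars for $|x|\geq2^{T-2}$. For the constant frame $e=(e_1,\ldots,e_k)$, the pair $(e,P_te)$ gives a positive multiple of $(|x|e_1,\ldots,|x|e_k)$. This proves (i).

The endpoints of $I$ lie on one orbit, and by (a) no other two points of $I$ do. So $I$ projects to an embedded circle $C\subset O$ which generates $\pi_1(O)$. Since $Df=1/2$ on $S$ along $I$, the space $S$ descends to a trivial subbundle over $C$. Its corank is $c+s=q$, and it meets $E$ only in zero.

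It remains to choose $\tau$ so that $V|_C$ lies in $S$. Take a continuous $\tau_0$ with $\tau_0\circ f=\tau_0+1$ and $\tau_0(re_1)=\log_2(4r_0/r)$ on $I$. The set $\{\tau_0\geq0\}\setminus\mathcal N$ is compact, and by (b) its projection to $O$ misses $C$. Subtract from $\tau_0$ a nonnegative function on $O$ which vanishes on $C$ and is large on this projection. The result is a time function with values in $[0,1]$ on $I$. By (c) and (\ref{eq:V}) the corresponding $V$ satisfies (ii).
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
Proposition~\ref{prp:base} gives a model with $m-c=4$. Applying Proposition~\ref{prp:spin} repeatedly with $p=k=0$, and discarding the frames, we obtain models of rank $0$ in all dimensions $m\geq m_0$.

Let $k\geq1$ and assume the theorem for $k-1$. Theorem~\ref{thm:diffeo} gives a quasi-hyperbolic cell diffeomorphism $h$ of $\RR^p$, where $p=m_{k-1}+s$, with a $(k-1)$-framing. For $m\geq m_k$ take a model of dimension $m-k$ and rank $0$. We have $m-k-c\geq p+2(k-1)+4$. So we can apply Proposition~\ref{prp:spin} with this $h$ a total of $k$ times, and we reach dimension $m$ and rank $k$.
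\end{proof}

\section{Removing tangencies by an isotopy}
\label{sec:tangency}

In this section we show that, when there is at least one dimension to spare, separating two families of subspaces is a problem in homotopy theory. Let $O$ be any closed manifold of dimension $n$. By a {\it closed family} we mean a closed subset of $TO$ whose fibers are linear subspaces. Their dimension is upper semi-continuous, but it need not be constant. By an {\it automorphism} of $TO$ we mean a continuous bundle automorphism covering the identity.

\begin{prp}
\label{prp:isotopy}
Let $E$ and $F$ be closed families with $\dim E_x+\dim F_x\leq n-1$ for all $x$. Suppose that there is an automorphism $G$ of $TO$, homotopic to the identity, with $G(F)\cap E=0$. Then there is a smooth diffeomorphism $\psi$ of $O$, isotopic to the identity, with $\psi_*F\cap E=0$.
\end{prp}

The proof uses the fundamental lemma of convex integration in its relative form~\cite[\S2.4]{G}, \cite[Chapter 2]{Spr}; see also~\cite{DMN}. We need the following case.

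\begin{lmm}[Gromov]
\label{lmm:loops}
Let $H$ be a finite dimensional vector space. Let $\Omega\subset\RR^n\times H$ be an open set whose slices $\Omega_x$ are connected and have convex hull $H$. Suppose that there is a continuous, compactly supported $\beta : \RR^n\to H$ with $\beta(x)\in\Omega_x$ for all $x$. Then there is a smooth, compactly supported $\gamma : \RR^n\times\RR/\ZZ\to H$ with $\gamma(x,t)\in\Omega_x$ and $\int_0^1\gamma(x,t)\,dt=0$ for all $x$.
\end{lmm}

\begin{proof}[Proof of Proposition~\ref{prp:isotopy}]
Call an automorphism a {\it shear} if it is supported in a chart $\RR^n$ and has there the form $\xi\mapsto\xi+\ell(\xi)\beta(x)$, where $\ell$ is a nonzero linear form and $\beta$ is continuous and compactly supported with values in $H\equiv\ker\ell$.

Suppose first that $G$ is a shear. In its chart put
$$\Omega_x\equiv\{\gamma\in H : (I+\gamma\otimes\ell)F_x\cap E_x=0\}.$$
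These are the slices of an open set, because $E$ and $F$ are closed. Since $\beta(x)\in\Omega_x$, we have $E_x\cap F_x\cap H=0$. It follows that
$$H\setminus\Omega_x=\{\eta-\xi : \eta\in E_x,\ \xi\in F_x,\ \ell(\eta)=\ell(\xi)=1\}.$$
This is either empty or an affine subspace of dimension at most $\dim E_x+\dim F_x-2\leq\dim H-2$. So $\Omega_x$ is connected with convex hull $H$. Take $\gamma$ from Lemma~\ref{lmm:loops} and put
$$\psi_N(x)\equiv x+\frac1N\int_0^{N\ell(x)}\gamma(x,t)\,dt.$$
Since $\gamma(x,\cdot)$ has mean zero, we have uniformly
$$\psi_N(x)=x+O(1/N),\qquad D\psi_N(x)=I+\gamma(x,N\ell(x))\otimes\ell+O(1/N).$$
The map $\psi_N$ preserves each hyperplane $\ell={\rm const}$, and for large $N$ it is $C^1$-close to the identity on each of them. So it is a compactly supported diffeomorphism, and the linear homotopy to the identity is an isotopy. Moreover $D\psi_N(F_x)\cap E_{\psi_N(x)}=0$ for all $x$ when $N$ is large. Otherwise we could pass to a limit of unit vectors and contradict $\gamma(x,t)\in\Omega_x$. This proves the proposition for a shear, with $\psi$ as $C^0$-close to the identity as we wish.

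In general we may rescale $G$ and its homotopy to have determinant one. Then $G$ is a product of automorphisms $\exp A$, with $A$ traceless and as small as we wish. By a partition of unity we may assume that each $A$ is compactly supported in a chart. The traceless matrices have a basis $v_j\otimes\ell_j$ with $\ell_j(v_j)=0$, and $(t_j)\mapsto\prod_j(I+t_jv_j\otimes\ell_j)$ is a local diffeomorphism onto a neighborhood of the identity in ${\rm SL}_n(\RR)$. Hence $G=G_l\cdots G_1$ is a product of shears.

We argue by induction on $l$. Apply the case of a shear to $G_1$, $F$ and $(G_l\cdots G_2)^{-1}E$. We obtain $\psi_1$ with $G_l\cdots G_2((\psi_1)_*F)\cap E=0$. If $\psi_1$ is sufficiently $C^0$-close to the identity, then by upper semi-continuity and compactness the dimension hypothesis holds for $E$ and $(\psi_1)_*F$. The induction hypothesis now applies.
\end{proof}

\section{Gluing two cells}
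\label{sec:gluing}

In this section we complete the proofs of the results stated in the introduction.

Let $n+1$ be a positive multiple of $2^{255}$. By the theorem of Hurwitz and Radon~\cite{Hu}, if $2^{4a+b}$ divides $n+1$ with $0\leq b\leq3$, then $S^n$ has $8a+2^b-1$ orthonormal vector fields. Thus our sphere has at least $511\geq2q$ of them. Put $k=q+1=255$. Since $n-s\geq m_{255}=163329$, Theorems~\ref{thm:models} and~\ref{thm:diffeo} give a cell diffeomorphism $f$ of $\RR^n$, together with $E$, $V$, $C$ and $S$ on $O=S^{n-1}\times\RR/\ZZ$.

We give $O$ the product metric. Let $O_\pm$ be the products of the two closed hemispheres of $S^{n-1}$ with the circle, and let $J(\omega,t)\equiv(\omega,-t)$.

\begin{lmm}
\label{lmm:normal}
Let $(u,w)$ be a standard field of orthonormal $2q$-frames on $O$, where $u$ and $w$ have $q$ vectors each. Then there are a diffeomorphism $\phi$ of $O$ isotopic to the identity and an automorphism $G$ of $TO$ homotopic to the identity with the following properties.
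\begin{enumerate}
\item On $O$ the fibers of $\phi_*E$ have dimension at most $n-q-1$, and every nonzero vector of $G(\phi_*E)$ makes an angle less than $\pi/4$ with $u^\perp$.
\item On $O_+$ the fibers of $\phi_*E$ have dimension at most $q$, and every nonzero vector of $G(\phi_*E)$ makes an angle less than $\pi/4$ with the span of $w$.
\end{enumerate}
The same holds with $O_-$ in place of $O_+$.
\end{lmm}

\begin{proof}
Extend $S$ to a subbundle containing $V$ over a tubular neighborhood of $C$. If the neighborhood is small, then still $S\cap E=0$. Since $n\geq4$, homotopic embedded circles in $O$ are isotopic. So there is $\phi$, isotopic to the identity, which carries this neighborhood over $O_+$. We replace $E$, $V$ and $S$ by their images under $\phi$. The field $V$ remains standard, and the assertions on dimensions follow from Theorem~\ref{thm:diffeo}.

We now change $E$, $V$ and $S$ by successive automorphisms homotopic to the identity. The first $q$ vectors of $V$ form a field homotopic to $u$, so we may assume that they are equal to $u$. A small neighborhood of $O_+$ has the homotopy type of a circle. Over it the orientable bundle $TO/S$ is trivial, so there is a field $w'$ of $q$-frames spanning a complement of $S$. The space of $q$-frames in $\RR^{n-q}$ is simply connected, so $w'$ and $w$ are homotopic there through frames independent of $u$. Hence an automorphism fixing $u$, which we cut off away from $O_+$, makes $w'=w$ near $O_+$. The complements of $w$ which contain $u$ form an affine space. So in the same way we can arrange that $S=w^\perp$ near $O_+$.

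Now multiply $w^\perp$ by a small positive number and fix $w$. By compactness this gives the angle condition in (ii). It preserves the span of $u$, so $E$ still meets this span only in zero. Then multiply $u$ by a small positive number and fix $u^\perp$. This gives the angle condition in (i), and it does not increase angles with the span of $w$.
\end{proof}

\begin{prp}
\label{prp:gluing}
There is a smooth diffeomorphism $\Psi$ of $O$, isotopic to $J$, with $\Psi_*E\cap E=0$.
\end{prp}

\begin{proof}
Restrict $2q$ orthonormal vector fields on $S^n$ to the equator $S^{n-1}$. Identifying the unit normal with $\partial/\partial t$, we obtain a field of frames $(u,w)$ on $O$ which does not depend on $t$. In a stereographic chart, and with respect to the fields $|x|e_j$, it is given by a map from $S^{n-1}$ to the space of frames. Up to homotopy this map extends over the ball, so $(u,w)$ is standard. The other stereographic chart shows that $J_*(u,w)$ is standard, and hence so is $J_*(w,u)$.

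Apply Lemma~\ref{lmm:normal} to $(u,w)$ and $O_+$ to get $\phi_+$ and $G_+$. Apply it to $J_*(w,u)$ and $O_-$ to get $\phi_-$ and $G_-$. Put
$$E_1\equiv(\phi_+)_*E,\qquad E_2\equiv(J\phi_-)_*E,\qquad G_1\equiv G_+,\qquad G_2\equiv J_*G_-J_*^{-1}.$$
On $O_+$ the nonzero vectors of $G_1(E_1)$ are within less than $\pi/4$ of the span of $w$, and those of $G_2(E_2)$ are within less than $\pi/4$ of $w^\perp$. On $O_-$ the same is true with $u^\perp$ and the span of $u$ respectively. Thus $G_1^{-1}G_2(E_2)\cap E_1=0$. At each point the dimensions of $E_1$ and $E_2$ add up to at most $q+(n-q-1)=n-1$. Proposition~\ref{prp:isotopy} gives $\psi$ with $\psi_*E_2\cap E_1=0$, and we put $\Psi\equiv\phi_+^{-1}\psi J\phi_-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Write $\Lambda=\Lambda(f)$. Lift $\Psi$ to a diffeomorphism $\widetilde\Psi$ of $\RR^n\setminus\Lambda=S^{n-1}\times\RR$. It interchanges the two ends, and $\widetilde\Psi\circ f^{-1}=f\circ\widetilde\Psi$. Take two copies of $\RR^n$, and identify each point $x\notin\Lambda$ of the second copy with the point $\widetilde\Psi(x)$ of the first. We obtain a closed smooth manifold $M$. It has a smooth diffeomorphism $F$ which is equal to $f$ on the first copy and to $f^{-1}$ on the second.

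We check that $M$ is the standard sphere. Write $\widetilde\Psi=\Theta\circ\widetilde J$, where $\widetilde J(\omega,t)=(\omega,-t)$ and $\Theta$ is the end of an isotopy lifted from $O$. Cutting off this isotopy gives a diffeomorphism equal to the identity for $t\ll0$ and to $\Theta$ for $t\gg0$. It extends by the identity over $\Lambda$. If we use it to change coordinates on the first copy, the gluing map becomes $\widetilde J$ near the set $\Lambda$ of the second copy. Put $D(T)\equiv\Lambda\cup\{t\leq T\}$. For large $T$, the manifold $M$ is then the union of $D(T)$ and $D(-T)$, glued by $\widetilde J$ near their boundaries. Each $D(\pm T)$ is carried to a round ball by an iterate of $f$, and this iterate is a translation in $t$. Hence $M$ is diffeomorphic to $S^n$.

Finally let $\xi$ be a tangent vector whose $DF$-orbit is bounded. If it is based on one of the two copies of $\Lambda$, it vanishes because $f$ is quasi-hyperbolic. Otherwise the forward orbit of its base point stays in a compact subset of the first copy, and the backward orbit stays in a compact subset of the second. So $\xi$ projects to a vector of $E\cap\Psi_*E$, and again it vanishes. Thus $F$ is quasi-Anosov.
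\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:expansive}]
This follows from Ma\~n\'e's theorem~\cite{M1}, and we recall the short argument for the implication that we need. If the corollary were false, there would be $F_j\to F$ in $C^1$ and pairs of distinct $F_j$-orbits $(x^j_i)$, $(y^j_i)$ with $\delta_j\equiv\sup_id(x^j_i,y^j_i)\to0$. Shift the indices so that $d(x^j_0,y^j_0)\geq\delta_j/2$. Along a subsequence the vectors $\delta_j^{-1}\exp^{-1}_{x^j_i}(y^j_i)$ converge, for every $i$, to a nonzero bounded orbit of $DF$. This contradicts Theorem~\ref{thm:sphere}. The last assertion holds because real analytic diffeomorphisms are $C^1$-dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cell}]
For $n\geq m_k+s$ take $f$ from Theorems~\ref{thm:models} and~\ref{thm:diffeo}. It is quasi-hyperbolic. It has an unstable $k$-frame at every point, given by the framing on $\Lambda(f)$ and by $V$ elsewhere.
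\end{proof}

\begin{thebibliography}{DMN}

\bibitem[ABP]{ABP} A.~Artigue, J.~Brum, R.~Potrie, {\it Local product structure for expansive homeomorphisms.} Topology Appl. {\bf 156} (2009), 674--685.

\bibitem[DMN]{DMN} F.~van Doorn, P.~Massot, O.~Nash, {\it Formalising the $h$-principle and sphere eversion.} Proceedings of CPP 2023, ACM (2023), 121--134.

\bibitem[FR]{FR} J.~Franks, C.~Robinson, {\it A quasi-Anosov diffeomorphism that is not Anosov.} Trans. Amer. Math. Soc. {\bf 223} (1976), 267--278.

\bibitem[G]{G} M.~Gromov, {\it Partial differential relations.} Springer (1986).

\bibitem[Hi]{Hi} K.~Hiraide, {\it Expansive homeomorphisms of compact surfaces are pseudo-Anosov.} Osaka J. Math. {\bf 27} (1990), 117--162.

\bibitem[H]{H} M.~W.~Hirsch, {\it Differential topology.} Springer (1976).

\bibitem[Hu]{Hu} D.~Husemoller, {\it Fibre bundles.} Third edition, Springer (1994).

\bibitem[IS]{IS} Y.~Ishii, J.~Smillie, {\it Homotopy shadowing.} Amer. J. Math. {\bf 132} (2010), 987--1029.

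\bibitem[JU]{JU} J.~F.~Jakobsen, W.~R.~Utz, {\it The non-existence of expansive homeomorphisms on a closed $2$-cell.} Pacific J. Math. {\bf 10} (1960), 1319--1321.

\bibitem[L]{L} J.~Lewowicz, {\it Expansive homeomorphisms of surfaces.} Bol. Soc. Brasil. Mat. {\bf 20} (1989), 113--133.

\bibitem[M1]{M1} R.~Ma\~n\'e, {\it Expansive diffeomorphisms.} Dynamical Systems, Warwick 1974, Lecture Notes in Math. {\bf 468}, Springer (1975), 162--174.

\bibitem[M2]{M2} R.~Ma\~n\'e, {\it Quasi-Anosov diffeomorphisms and hyperbolic manifolds.} Trans. Amer. Math. Soc. {\bf 229} (1977), 351--370.

\bibitem[P]{P} R.~V.~Plykin, {\it Sources and sinks of A-diffeomorphisms of surfaces.} Mat. Sb. {\bf 94} (1974), 243--264.

\bibitem[RUV]{RUV} J.~Rodriguez Hertz, R.~Ures, J.~L.~Vieitez, {\it On manifolds supporting quasi-Anosov diffeomorphisms.} C. R. Math. Acad. Sci. Paris {\bf 334} (2002), 321--323.

\bibitem[SS]{SS} R.~J.~Sacker, G.~R.~Sell, {\it Existence of dichotomies and invariant splittings for linear differential systems I.} J. Differential Equations {\bf 15} (1974), 429--458.

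\bibitem[Sh]{Sh} K.~Shiraiwa, {\it Manifolds which do not admit Anosov diffeomorphisms.} Nagoya Math. J. {\bf 49} (1973), 111--115.

\bibitem[Spa]{Spa} R.~Spatzier, {\it On the work of Zhiren Wang on rigidity in dynamics.} Preprint, arXiv:2512.24444.

\bibitem[Spr]{Spr} D.~Spring, {\it Convex integration theory.} Birkh\"auser (1998).

\bibitem[U]{U} W.~R.~Utz, {\it Unstable homeomorphisms.} Proc. Amer. Math. Soc. {\bf 1} (1950), 769--774.

\bibitem[V]{V} J.~L.~Vieitez, {\it Lyapunov functions and expansive diffeomorphisms on 3D-manifolds.} Ergodic Theory Dynam. Systems {\bf 22} (2002), 601--632.

\end{thebibliography}

\end{document}
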